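\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bs}{\mathbf{s}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Cp}{Cap}

\begin{document}

\title{Multiple points and polar sets of Gaussian random fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

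\begin{abstract}
The Brownian sheet is known to have no $k$-multiple points in the critical dimensions. We determine, for every $k\ge1$ and in every dimension, exactly which Borel sets contain $k$-multiple points with positive probability. We do so for a class of Gaussian fields that includes fractional Brownian sheets, fractional Brownian motion and the solution of the linear stochastic heat equation. The criterion is the positivity of a capacity, and it comes from a two-sided estimate that requires no Markov property. In the critical dimensions, the probability of a $k$-multiple point up to an error $\eps$ is of exact order $1/\log(1/\eps)$. The case $k=1$ characterizes the polar sets of these fields and proves a conjecture of Hakiki, Lee and Xiao.
\end{abstract}

\maketitle

\section{Introduction and main theorems}

Let $T\subset\R^N$ be open, and let $X=(X^1,\dots,X^d)$ be a continuous centered Gaussian random field indexed by $T$, with i.i.d.\ components, on a complete probability space. For $k\ge1$, we write $M_k$ for the set of its \emph{$k$-multiple points}: those $x\in\R^d$ for which the equation $X(t)=x$ has at least $k$ solutions in $T$. Thus $M_1$ is the range of $X$, and a set that is a.s.\ disjoint from $M_1$ is called \emph{polar}.

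The model example is the Brownian sheet on $T=(0,\infty)^N$. Khoshnevisan \cite{K97} showed that it has $k$-multiple points if $(k-1)d<2kN$ and has none if $(k-1)d>2kN$. In the critical case $(k-1)d=2kN$, their absence was proved in \cite{DKNWX} for $k=2$ and by Dalang and Mueller \cite{DM} for all $k$. Talagrand \cite{T98} had settled the critical case for fractional Brownian motion by a covering argument. Dalang, Lee, Mueller and Xiao \cite{DLMX} extended that argument to a large class of fields, including fractional Brownian sheets and solutions of linear stochastic heat and wave equations.

These theorems decide whether $M_k$ is empty. The more general problem is to decide whether $M_k$ meets a given set $A$. For the Brownian sheet, Khoshnevisan and Shi \cite{KS} solved it for $k=1$ in terms of capacity. The case $k=2$ is in \cite{DKNWX}. For larger $k$ and parameters with no common coordinate, \cite{DM} reduces the problem to independent sheets, to which the method of Peres \cite{P96} applies. All of this depends on the Markovian structure of the sheet.

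For fractional Brownian motion, fractional Brownian sheets and the heat equation, the known bounds do not match, even for $k=1$. The hitting probability is bounded below by a capacity, but above by a Hausdorff measure \cite{X99,BLX,DKN}. The gap has been closed for single points \cite{DMX}, and the problem for general sets is described as open in \cite{HLX}. For $k\ge2$ and one-parameter fractional Brownian motion, positive capacity is known to be sufficient \cite{LLP}. Here we close the gap for all $k$ and all Borel sets.

Call $\sigma$ a \emph{gauge} if it is a concave increasing homeomorphism of $[0,\infty)$ and there is $K$ such that $\sigma(Kh)\ge2\sigma(h)$ for all $h$. Fix gauges $\sigma_1,\dots,\sigma_N$, with inverses $h_1,\dots,h_N$, and define the metric
\[
\rho(s,t)=\max_{1\le\ell\le N}\sigma_\ell(|s_\ell-t_\ell|).
\]
We assume that the following two conditions hold for every compact $D\subset T$.

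\smallskip\noindent
\textbf{(A1)} There is $C$ such that, for $s,t,u\in D$ with $0<\rho(s,t)\le\rho(u,t)$,
\[
\bigl|\E\bigl[(X^1(s)-X^1(t))(X^1(u)-X^1(t))\bigr]\bigr|
\le \frac{C\rho(s,t)\rho(u,t)}{\log\log\bigl(10\rho(u,t)/\rho(s,t)\bigr)}.
\]

\noindent
\textbf{(A2)} For each $\delta>0$ there is $c>0$ such that, for $s\in D$, $1\le\ell\le N$ and $0<h\le1$,
\[
\Var\bigl(X^1(s)\bigm| X^1(u):u\in D,\ |u_\ell-s_\ell|\ge h\text{ or }|u-s|\ge\delta\bigr)\ge c\,\sigma_\ell(h)^2 .
\]

Without its denominator, (A1) would be the usual bound $\|X^1(s)-X^1(t)\|_2\le C\rho(s,t)$. The denominator asks for a slight decorrelation between increments of very different sizes. Condition (A2) is a form of sectorial local nondeterminism, and it follows from strong local nondeterminism.

Set
\[
v(r)=\prod_{\ell=1}^N h_\ell(r),\qquad
\kappa(r)=1+\int_{r\wedge1}^1\frac{v(u)}{u^{d+1}}\,du\qquad(r\ge0).
\]
For $\eps\ge0$, a finite measure $\mu$ and a Borel set $A\subset\R^d$, define
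\[
I_{k,\eps}(\mu)=\iint\kappa(|x-y|\vee\eps)^k\,\mu(dx)\mu(dy),\qquad
\Cp_{k,\eps}(A)=\Bigl[\inf_\mu I_{k,\eps}(\mu)\Bigr]^{-1},
\]
where the infimum is over probability measures with compact support in $A$. We write $\Cp_k$ for $\Cp_{k,0}$. If $\sigma_\ell(h)=h^{H_\ell}$ and $Q=\sum_\ell1/H_\ell$, then for small $r$,
\begin{equation}\label{power}
\kappa(r)\asymp r^{-(d-Q)}\ \text{ if }d>Q,\qquad
\kappa(r)\asymp\log(1/r)\ \text{ if }d=Q,\qquad
\kappa(r)\asymp1\ \text{ if }d<Q.
\end{equation}
Here $\asymp$ means that the ratio lies between two positive constants. In particular, for $d>Q$, $\Cp_k$ has the same null sets as the Bessel--Riesz capacity of dimension $k(d-Q)$.

\begin{theorem}\label{main}
Assume \textup{(A1)} and \textup{(A2)}. For every $k\ge1$ and every Borel set $A\subset\R^d$,
\[
\P\{M_k\cap A\ne\varnothing\}>0\quad\text{if and only if}\quad \Cp_k(A)>0.
\]
In particular, $M_k=\varnothing$ a.s.\ if and only if $\int_0^1\kappa(r)^kr^{d-1}\,dr=\infty$.
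\end{theorem}

We deduce this from a quantitative statement. A \emph{box} is a product of $N$ nondegenerate compact intervals. Given boxes $R_1,\dots,R_k\subset T$, consider the event
\[
E_\eps(A)=\bigl\{\exists\,x\in A,\ t^1\in R_1,\dots,t^k\in R_k:\ |X(t^i)-x|\le\eps\text{ for all }i\bigr\}.
\]

\begin{theorem}\label{quant}
Assume \textup{(A1)} and \textup{(A2)}. Fix $k\ge1$, pairwise disjoint boxes $R_1,\dots,R_k\subset T$ and $M>0$. There is $C<\infty$ such that, for all compact $A\subset[-M,M]^d$ and all $\eps\in[0,1]$,
\[
C^{-1}\Cp_{k,\eps}(A)\le\P(E_\eps(A))\le C\Cp_{k,\eps}(A).
\]
\end{theorem}

The projections of the boxes on the axes may overlap. In that situation the decoupling of the Brownian sheet by absolute continuity fails \cite[Remark 3.2]{DM}.

For the examples, let $\Gamma_H(s,t)=\frac12(|s|^{2H}+|t|^{2H}-|s-t|^{2H})$, where $0<H<1$.

\begin{corollary}\label{examples}
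Theorems \ref{main} and \ref{quant} hold, with $\kappa$ as in \eqref{power}, for the following fields:
\begin{enumerate}
\item[(a)] fractional Brownian motion on $\R^N\setminus\{0\}$, with covariance $\Gamma_H$ and $Q=N/H$;
\item[(b)] the fractional Brownian sheet on $(0,\infty)^N$, with covariance $\prod_\ell\Gamma_{H_\ell}(s_\ell,t_\ell)$ and $Q=\sum_\ell1/H_\ell$;
\item[(c)] the solution of $\partial_\tau X=\frac12\partial_z^2X+\dot W$ on $(0,\infty)\times\R$, with zero initial condition, $\R^d$-valued space-time white noise $\dot W$, and $Q=6$.
\end{enumerate}
For each of them, in the critical case $(k-1)d=kQ$,
\begin{equation}\label{rate}
\P\bigl(E_\eps([-M,M]^d)\bigr)\asymp\frac1{\log(1/\eps)},\qquad0<\eps\le\tfrac12 .
\end{equation}
\end{corollary}

The main theorem of \cite{DM} is obtained by taking $H_\ell=\frac12$ in (b) and letting $\eps\downarrow0$ in \eqref{rate}. General gauges give the next statement. It was conjectured by Hakiki, Lee and Xiao \cite{HLX}, who proved the ``only if'' part in general and the ``if'' part for $\sigma(r)=r^H(\log(1/r))^\gamma$.

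\begin{corollary}\label{points}
Let $X$ be indexed by $\R^N$, and let $X^1$ have covariance $\int(e^{is\cdot\xi}-1)(e^{-it\cdot\xi}-1)\,\nu(d\xi)$. Let $\sigma$ be positive, continuous and nondecreasing on $(0,\delta_0]$, and regularly varying at $0$ with index $H\in(0,1)$. Instead of \textup{(A1)} and \textup{(A2)}, assume that
\begin{align*}
\|X^1(s)-X^1(t)\|_2&\le C\sigma(|s-t|)&&\text{for }0<|s-t|\le\delta_0,\\
\Var\bigl(X^1(t)\bigm|X^1(s):r\le|s-t|\le\delta_0\bigr)&\ge c\,\sigma(r)^2&&\text{for }0<r\le|t|\wedge\delta_0.
\end{align*}
Then, for each $x\in\R^d$, $\P\{\exists\,t\ne0:X(t)=x\}=0$ if and only if $\int_0^{\delta_0}r^{N-1}\sigma(r)^{-d}\,dr=\infty$.
\end{corollary}

The lower bound in Theorem \ref{quant} is a standard second moment argument, as in \cite{BLX,LLP}. For the upper bound we start from the scheme of \cite{KS} (see also \cite{FS} for Markov processes): a hit should force a conditional expectation of an occupation integral to be large, and Doob's inequality, iterated as in \cite{C70}, bounds the probability of this. Without the Markov property, the conditional law of the field has a drift. At a hitting point, this drift could carry the field away from $A$ at precisely the scales that contribute to the potential.

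The new step, Proposition \ref{fast}, shows that the probability of such a hit is itself at most a constant times the capacity. It shares with \cite{T98} the idea of examining the oscillation at many scales, but here the scales are weighted by the equilibrium potential of $A$. We work with a dyadic version of the kernel, as in \cite{PP,P96}.

We do not know whether the denominator in (A1) can be removed. The hypotheses of \cite{DLMX} involve no local nondeterminism, and we make no claim about the wave equations treated there. A capacity criterion for random closed sets, with applications to loop soups and SLE, is given in the recent preprint \cite{Loop}; we do not use it and have not compared its hypotheses with ours.

Section \ref{s2} derives Theorem \ref{main} and the corollaries from Theorem \ref{quant}. Section \ref{s3} reduces Theorem \ref{quant} to two propositions, which are proved in Section \ref{s4}.

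\section{Proof of Theorem \ref{main} and of Corollaries \ref{examples} and \ref{points}}\label{s2}

In this section we take Theorem \ref{quant} for granted.

\begin{proof}[Proof of Theorem \ref{main}]
The set $M_k$ is the union of the random compact sets $X(R_1)\cap\dots\cap X(R_k)$, over the countably many $k$-tuples of disjoint boxes in $T$ with rational corners. By Choquet's capacitability theorem, the probability that a random compact set meets a Borel set $A$ is the supremum of the probabilities that it meets the compact subsets of $A$. The first assertion therefore follows from Theorem \ref{quant} with $\eps=0$.

Let $\mu$ be a probability measure on $[-M,M]^d$ and $0<r\le1$. Partitioning the cube into at most $Cr^{-d}$ sets of diameter at most $r$ and using the Cauchy--Schwarz inequality gives $(\mu\times\mu)\{|x-y|\le r\}\ge cr^d$. The uniform measure satisfies the reverse inequality, with another constant. As $\kappa$ is nonincreasing and equals $1$ on $[1,\infty)$, it follows that
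\begin{equation}\label{cube}
\frac1{\Cp_{k,\eps}([-M,M]^d)}\asymp\int_0^1\kappa(r\vee\eps)^kr^{d-1}\,dr,\qquad0\le\eps\le1.
\end{equation}
The case $\eps=0$ gives the second assertion.
\end{proof}

To check the hypotheses, we use two sufficient conditions. First, (A1) holds if there is $\gamma>0$ such that, for $s,t,u\in D$ with $0<\rho(s,t)\le\rho(u,t)$,
\begin{equation}\label{B1}
\bigl|\E\bigl[(X^1(s)-X^1(t))(X^1(u)-X^1(t))\bigr]\bigr|\le C\rho(s,t)^{1+\gamma}\rho(u,t)^{1-\gamma}.
\end{equation}
Second, (A2) holds if, for all $s\in D$ and all small $r>0$,
\begin{equation}\label{B2}
\Var\bigl(X^1(s)\bigm|X^1(u):u\in D,\ \rho(u,s)\ge r\bigr)\ge cr^2.
\end{equation}
Indeed, every $u$ in (A2) satisfies $\rho(u,s)\ge\sigma_\ell(h)\wedge r'$, where $r'>0$ is a small constant depending on $\delta$.

\begin{proof}[Proof of Corollary \ref{examples}]
We bound conditional variances with test functions, following Pitt \cite{Pitt}. If $\phi$ belongs to the Cameron--Martin space $\mathcal H$ of $X^1$ and $\phi(s)=1$, then the Cauchy--Schwarz inequality gives
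\begin{equation}\label{test}
\Var\bigl(X^1(s)\bigm|X^1(u):\phi(u)=0\bigr)\ge\|\phi\|_{\mathcal H}^{-2}.
\end{equation}

(a) Take $\sigma_\ell(h)=h^H$. Let $a=|s-t|$ and $b=|u-t|$. If $a\le b$, the left-hand side of \eqref{B1} equals
\[
\tfrac12\bigl|a^{2H}+b^{2H}-|u-s|^{2H}\bigr|\le C(a^{2H}+ab^{2H-1})\le Ca^{H(1+\gamma)}b^{H(1-\gamma)}
\]
for any $0<\gamma\le\min(1,(1-H)/H)$. By symmetry, the final bound holds a fortiori if $a>b$. This proves \eqref{B1}. By the spectral representation of $\Gamma_H$, every $\phi\in C_c^\infty(\R^N\setminus\{0\})$ satisfies $\|\phi\|_{\mathcal H}^2\le C\int|\hat\phi(\xi)|^2|\xi|^{N+2H}d\xi$. For a fixed bump function rescaled to width $h$, this is $Ch^{-2H}$. So \eqref{test} gives \eqref{B2}.

(b) Take $\sigma_\ell(h)=h^{H_\ell}$ and $\gamma=\min_\ell\min(1,(1-H_\ell)/H_\ell)$. Write each increment in \eqref{B1} as a sum of $N$ increments parallel to the axes. For two increments along the same axis, the covariance is a bounded multiple of the one estimated in (a), with $N=1$. For different axes $\ell$ and $\ell'$, its absolute value is at most
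\[
C|s_\ell-t_\ell|^{2H_\ell\wedge1}|u_{\ell'}-t_{\ell'}|^{2H_{\ell'}\wedge1}\le C\rho(s,t)^{1+\gamma}\rho(u,t)^{1+\gamma}.
\]
This proves \eqref{B1}. The space $\mathcal H$ is the tensor product of the one-parameter spaces. Fix a small $\delta'>0$ depending on $D$ and $\delta$. Let $\phi$ be a product of bump functions centered at $s$, of width $h\wedge\delta'$ in coordinate $\ell$ and of width $\delta'$ in the others. Then $\|\phi\|_{\mathcal H}^2\le Ch^{-2H_\ell}$, and \eqref{test} gives (A2).

(c) Take $\sigma_1(h)=h^{1/4}$ and $\sigma_2(h)=h^{1/2}$. With $p_r$ the $N(0,r)$ density, the covariance is
\[
\Gamma\bigl((\tau,z),(\tau',z')\bigr)=\frac12\int_{|\tau-\tau'|}^{\tau+\tau'}p_r(z-z')\,dr.
\]
Since $p_r\le r^{-1/2}$ and $\int_0^\infty|p_r'(z)|\,dr\le1$, we have $|\Gamma(s,u)-\Gamma(t,u)|\le C\rho(s,t)^2$. This gives \eqref{B1} with $\gamma=1$. For $\phi\in C_c^\infty(T)$, we have $\|\phi\|_{\mathcal H}\le\|(\partial_\tau-\frac12\partial_z^2)\phi\|_{L^2}$. For a bump function of width $r^4$ in $\tau$ and $r^2$ in $z$, this is $Cr^{-1}$, and \eqref{B2} follows.

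Finally, if $(k-1)d=kQ$, then $\kappa(r)^k\asymp r^{-d}$ on $(0,1]$. Thus \eqref{rate} follows from \eqref{cube} and Theorem \ref{quant}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{points}]
By the smooth variation theorem \cite[Theorem 1.8.2]{BGT}, $\sigma$ is asymptotic at $0$ to a smooth function $\tilde\sigma$ with $r\tilde\sigma'/\tilde\sigma\to H$ and $r^2\tilde\sigma''/\tilde\sigma\to H(H-1)$. Continue $\tilde\sigma$ beyond a small value of $r$ by the multiple of a power that has the same value and derivative there. The result is a gauge comparable to $\sigma$ on $(0,\delta_0]$. So we may assume that $\sigma$ is a gauge and that $\gamma\le r\sigma'/\sigma\le1-\gamma$ for some $\gamma>0$.

Take $\sigma_\ell=\sigma$ for all $\ell$, and let $T$ be an open ball of diameter at most $\delta_0$ that does not contain $0$. Then \eqref{B2} holds by assumption. Averaging the bound on the increments over $|s-t|\le h$ gives
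\[
\int(1\wedge h|\xi|)^2\,\nu(d\xi)\le C\sigma(h)^2,\qquad0<h\le\delta_0.
\]
Let $a=|s-t|_\infty\le b=|u-t|_\infty$ and $h=\sqrt{ab}$. The left-hand side of \eqref{B1} is at most $C\int(1\wedge a|\xi|)(1\wedge b|\xi|)\,\nu(d\xi)$. Splitting this integral at $|\xi|=1/h$ and using the Cauchy--Schwarz inequality, we bound it by
\[
C\Bigl(\frac ah\sigma(h)\sigma(b)+\sigma(a)\sigma(h)\Bigr)\le C\sigma(a)\sigma(b)\Bigl(\frac ab\Bigr)^{\gamma/2}.
\]
Since $a/b\le\sigma(a)/\sigma(b)$, this proves \eqref{B1} with $\gamma/2$ in place of $\gamma$.

Countably many such balls cover $\R^N\setminus\{0\}$. By Theorem \ref{main} with $k=1$, the point $x$ is a.s.\ not hit if and only if $\kappa(0)=\infty$. To conclude, observe that by Fubini's theorem,
\[
\kappa(0)-1=\frac Nd\int_0^{\sigma^{-1}(1)}r^{N-1}\bigl(\sigma(r)^{-d}-1\bigr)\,dr.\qedhere
\]
\end{proof}

\section{Proof of Theorem \ref{quant}}\label{s3}

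Choose pairwise disjoint boxes $R_i'\subset T$ such that $R_i$ lies in the interior of $R_i'$. Set
\[
D=\bigcup_iR_i',\qquad\bR=\prod_iR_i,\qquad\bR'=\prod_iR_i',
\]
and let $\bR^0$ be a countable dense subset of $\bR$. We write $\bt=(t^1,\dots,t^k)$ for elements of $\bR'$. Condition (A2) will be used with $\delta$ the least distance between two of the $R_i'$ (with $\delta=1$ if $k=1$). From now on, constants depend only on the law of $X$, the gauges, $k$, $M$ and the boxes. They never depend on $A$ or $\eps$. Taking $u=s$ in (A1) gives
\begin{equation}\label{incr}
\|X^1(s)-X^1(t)\|_2\le C\rho(s,t),\qquad s,t\in D.
\end{equation}

\begin{lemma}\label{nondeg}
For $\bs,\bt\in\bR'$ and $\alpha,\beta\in\R^k$,
\[
\Var\Bigl(\sum_i\bigl[\alpha_iX^1(t^i)+\beta_i(X^1(s^i)-X^1(t^i))\bigr]\Bigr)\asymp\sum_i\bigl[\alpha_i^2+\beta_i^2\rho(s^i,t^i)^2\bigr].
\]
\end{lemma}

\begin{proof}
The upper bound follows from \eqref{incr}. Let $Y$ denote the sum on the left. If $s^i\ne t^i$, condition on $X^1(t^i)$ and on the values of $X^1$ in the other boxes. Apply (A2) at $s^i$, with $\ell$ attaining the maximum in $\rho(s^i,t^i)$ and $h=|s^i_\ell-t^i_\ell|\wedge1$. This gives $|\beta_i|\rho(s^i,t^i)\le C\|Y\|_2$. By \eqref{incr}, it follows that $\|\sum_i\alpha_iX^1(t^i)\|_2\le C\|Y\|_2$. Applying (A2) at $t^i$ with $h=1$ now gives $|\alpha_i|\le C\|Y\|_2$.
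\end{proof}

In particular, for $\bu\in\bR'$, the covariance matrix of $V_\bu=(X(u^1),\dots,X(u^k))$ is comparable to the identity. So the density of $V_\bu$ is bounded above, and is bounded below on bounded sets, uniformly in $\bu$. By \eqref{incr} and the Gaussian regression formula, there is also $C_1$ such that
\begin{equation}\label{regress}
\bigl|\E[X(s)-X(t)\mid V_\bu]\bigr|\le C_1\rho(s,t)|V_\bu|,\qquad s,t\in D.
\end{equation}

Fix $r_0\in(0,1]$ so small that $2kC_1r_0\le1$, that $h_N(r_0)\le1$, and that the closed $\rho$-ball of radius $2r_0$ about any point of $R_i$ lies in $R_i'$. For $j\ge0$, set
\[
r_j=2^{-j}r_0,\qquad w_j=v(r_j)r_j^{-d},\qquad g_j=w_0+\dots+w_j.
\]
A $\rho$-ball of radius $r$ has volume $2^Nv(r)$. The definition of a gauge gives
\begin{equation}\label{doubling}
2h_\ell(r)\le h_\ell(2r)\le Ch_\ell(r).
\end{equation}
Consequently,
\begin{equation}\label{kappa}
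w_{j+1}\asymp w_j,\qquad\kappa(r_j)\asymp g_j,\qquad\kappa(r/2)\le C\kappa(r).
\end{equation}
For a finite measure $\mu$ on $[-M,M]^d$ and $0<\eps\le1$, define the occupation integral
\[
L_\eps(\mu)=\int\mu(dy)\int_{\bR'}\prod_{i=1}^k\eps^{-d}\one\{|X(s^i)-y|\le\eps\}\,d\bs .
\]

\begin{lemma}\label{second}
$\E[L_\eps(\mu)^2]\le CI_{k,\eps}(\mu)$.
\end{lemma}

\begin{proof}
We have $\eps^{-d}\one\{|z|\le\eps\}\le Cf_\eps(z)$, where $f_\eps$ is the $N(0,\eps^2\mathrm{Id})$ density. Let $Z_i,Z_i'$ be independent standard Gaussian vectors in $\R^d$, independent of $X$. The quantity $\E\prod_if_\eps(X(t^i)-x)f_\eps(X(s^i)-y)$ is the density of
\[
\bigl(X(t^i)+\eps Z_i,\ X(s^i)-X(t^i)+\eps(Z_i'-Z_i)\bigr)_{i\le k}
\]
at the point $(x,y-x)_{i\le k}$. Put $\rho_i=\rho(s^i,t^i)\vee\eps$. By Lemma \ref{nondeg}, the covariance of this vector is comparable, as a quadratic form, to the diagonal matrix with entries $1$ and $\rho_i^2$. The density is therefore at most
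\[
C\prod_i\rho_i^{-d}\exp\bigl(-c|x-y|^2/\rho_i^2\bigr)\le C\prod_i\bigl(\rho_i\vee|x-y|\bigr)^{-d}.
\]
Decomposing $D$ according to the annuli $r_{j+1}<\rho(s,t)\le r_j$ gives, for $r>0$,
\[
\int_D(\rho(s,t)\vee r)^{-d}\,ds\le C\Bigl(1+\sum_{j:\,r_j\ge r}w_j\Bigr)\le C\kappa(r).
\]
Take $r=|x-y|\vee\eps$, and integrate over $\bs$, $\bt$, $x$ and $y$.
\end{proof}

We now prepare the upper bound. Fix a nonempty compact $A\subset[-M,M]^d$ and $n\ge0$, and let $\eps=r_n$. Let $\cD_j$ be the partition of $\R^d$ into the cubes $r_j(z+[0,1)^d)$, $z\in\mathbb Z^d$. Write $\Delta_j(x)$ for the cube of $\cD_j$ that contains $x$, and define the symmetric kernel
\[
G(x,y)=\sum_{j=0}^nw_j\one\{y\in\Delta_j(x)\}.
\]
Let $A_n\subset A$ consist of one point from each cube of $\cD_n$ that meets $A$.

\begin{lemma}\label{equil}
There is a measure $\mu$ on $A_n$ such that
\begin{equation}\label{potential}
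\int G(x,y)^k\,\mu(dy)=1\qquad\text{for all }x\in A_n.
\end{equation}
Its total mass $m$ satisfies $I_{k,\eps}(\mu)\le Cm$ and $m\le C\Cp_{k,\eps}(A)$.
\end{lemma}

\begin{proof}
Minimize $\iint G^k\,d\mu_0\,d\mu_0$ over probability measures $\mu_0$ on the finite set $A_n$. Let $\mu$ be a minimizer divided by the minimum, which is positive. The first-order conditions say that $U(x)=\int G(x,y)^k\mu(dy)$ is at least $1$ on $A_n$ and equals $1$ on the support of $\mu$. Given $x\in A_n$, choose $x'$ in the support with $G(x,x')$ maximal. Any cube of $\cD_0,\dots,\cD_n$ that contains $x$ and meets the support also contains $x'$. Hence $U(x)\le U(x')=1$. This proves \eqref{potential}, and so $\iint G^k\,d\mu\,d\mu=m$.

Put $\theta_j=g_j^k-g_{j-1}^k$, with $g_{-1}=0$. Since the cubes are nested, and by \eqref{kappa},
\[
G(x,y)^k=\sum_{j=0}^n\theta_j\one\{y\in\Delta_j(x)\},\qquad
\kappa(|x-y|\vee\eps)^k\le C+C\sum_{j=0}^n\theta_j\one\{|x-y|\le r_j\}.
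\]
Points at distance at most $r_j$ lie in equal or adjacent cubes of $\cD_j$, so
\[
(\mu\times\mu)\{|x-y|\le r_j\}\le3^d\sum_{\Delta\in\cD_j}\mu(\Delta)^2.
\]
Also $m^2\le C\sum_{\Delta\in\cD_0}\mu(\Delta)^2$. Therefore $I_{k,\eps}(\mu)\le C\iint G^k\,d\mu\,d\mu=Cm$. Finally, $\Cp_{k,\eps}(A)\ge m^2/I_{k,\eps}(\mu)\ge m/C$.
\end{proof}

With this measure $\mu$, define for $x\in A_n$ and $0\le j\le n$
\[
a_j(x)=w_j\int_{\Delta_j(x)}G(x,y)^{k-1}\,\mu(dy).
\]
By \eqref{potential}, $\sum_ja_j(x)=1$. We think of $a_j(x)$ as the share of scale $j$ in the potential at $x$. For $\bt\in\bR$, the normalized oscillations at scale $j$ are
\[
\omega_j(t^i)=r_j^{-1}\sup_{\rho(s,t^i)\le r_j}|X(s)-X(t^i)|,\qquad\Omega_j(\bt)=\sum_{i=1}^k\omega_j(t^i).
\]
Let $b=2+\sqrt d$, and set
\[
E(\bt,x)=\{|X(t^i)-x|<b\eps\text{ for all }i\}.
\]
By continuity of $X$,
\begin{equation}\label{cover}
E_\eps(A)\subset\bigcup_{\bt\in\bR^0}\bigcup_{x\in A_n}E(\bt,x).
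\end{equation}
The first ingredient of the upper bound controls the hits at which the weighted oscillation is large.

\begin{proposition}\label{fast}
There are constants $\Lambda$ and $C$ such that the event
\[
\cB=\bigcup_{\bt\in\bR^0}\bigcup_{x\in A_n}\Bigl(E(\bt,x)\cap\Bigl\{\sum_{j=0}^na_j(x)\Omega_j(\bt)>\Lambda\Bigr\}\Bigr)
\]
satisfies $\P(\cB)\le Cm$.
\end{proposition}

The second ingredient detects the remaining hits. For each $i$, consider the filtration
\[
\cF^i_a=\sigma\bigl(X(u):u\in D,\ u\notin R_i'\text{ or }u_N\le a\bigr),\qquad a\in\R.
\]
Write $\E^i_a$ for conditional expectation given $\cF^i_a$, and for $\bt\in\bR$ set
\[
\Pi_\bt=\E^1_{t^1_N}\E^2_{t^2_N}\cdots\E^k_{t^k_N}.
\]
The factors need not commute. However, they preserve order, so each supremum can be moved inside the preceding factors. Applying Doob's $L^2$ inequality $k$ times gives
\begin{equation}\label{doob}
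\Bigl\|\sup_{\bt\in\bR^0}\Pi_\bt F\Bigr\|_2\le2^k\|F\|_2\qquad\text{for }F\ge0.
\end{equation}

\begin{proposition}\label{detect}
There is a constant $C_2$ such that, for all $\bt\in\bR^0$ and $x\in A_n$,
\[
\Pi_\bt\bigl(C_2L_\eps(\mu)+\one_\cB\bigr)\ge\tfrac38\qquad\text{a.s.\ on }E(\bt,x).
\]
\end{proposition}

We postpone the proofs of these propositions and finish that of the theorem.

\begin{proof}[Proof of Theorem \ref{quant}]
We may assume $A\ne\varnothing$. For $\eps=r_n$, combining \eqref{cover}, Proposition \ref{detect} and \eqref{doob} gives
\[
\P(E_\eps(A))\le C\bigl(\E[L_\eps(\mu)^2]+\P(\cB)\bigr).
\]
By Lemmas \ref{second} and \ref{equil} and Proposition \ref{fast}, this is at most $Cm\le C\Cp_{k,\eps}(A)$. The upper bound extends to $r_{n+1}<\eps\le r_n$ by monotonicity of $E_\eps(A)$ and \eqref{kappa}. For $\eps>r_0$ it is trivial, because $\Cp_{k,\eps}(A)\ge\kappa(r_0)^{-k}$.

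For the lower bound, let $0<\eps\le1$ and let $\mu_0$ be any probability measure on $A$. Define $L'$ in the same way as $L_\eps(\mu_0)$, with $\bR$ in place of $\bR'$. Then $\{L'>0\}\subset E_\eps(A)$, and $\E L'\ge c$ by the lower bound on the density of $V_\bs$. The Cauchy--Schwarz inequality and Lemma \ref{second} give $\P(E_\eps(A))\ge c/I_{k,\eps}(\mu_0)$, as required.

It remains to treat $\eps=0$. By compactness, $E_\eps(A)$ decreases to $E_0(A)$ as $\eps\downarrow0$. Let $\mu_\eps$ minimize $I_{k,\eps}$ among probability measures on $A$, and let $\mu_*$ be a weak limit along a sequence $\eps\downarrow0$. For $\eta>0$,
\[
I_{k,\eta}(\mu_*)=\lim I_{k,\eta}(\mu_\eps)\le\lim1/\Cp_{k,\eps}(A).
\]
Letting $\eta\downarrow0$ gives $\Cp_k(A)\ge\lim\Cp_{k,\eps}(A)$, and the reverse inequality is clear. So both bounds pass to the limit.
\end{proof}

\section{Proof of Propositions \ref{fast} and \ref{detect}}\label{s4}

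We use two standard facts about a continuous centered Gaussian process on a compact set, with supremum $S$; see \cite[Theorems 1.3.3 and 2.1.1]{AT}. Dudley's bound states that $\E S\le C\int_0^\infty\sqrt{\log\mathcal N(\eta)}\,d\eta$, where $\mathcal N(\eta)$ is the covering number for the canonical metric. Borell's inequality states that $\P\{S>\E S+y\}\le\exp(-y^2/(2\varsigma^2))$ for $y>0$, if all variances are at most $\varsigma^2$.

The following lemma is the only place where the denominator in (A1) is needed.

\begin{lemma}\label{LD}
For each $\beta>0$ there are constants $\lambda$ and $C$ with the following property. Let $J\subset\{0,1,\dots\}$ be a finite set with largest element $j$, let $p\ge|J|$, and let $z\in[-M,M]^d$. Then
\[
\P\Bigl\{\exists\,\bt\in\bR^0:\ \max_i|X(t^i)-z|\le2br_j\ \text{ and }\ \sum_{l\in J}\Omega_l(\bt)>\lambda p\Bigr\}\le Cw_j^{-k}p^{-\beta}.
\]
\end{lemma}

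\begin{proof}
Each $R_i$ is covered by at most $C/v(r_j)$ balls of $\rho$-radius $r_j$ centered in $R_i$. So it suffices to fix $\bu\in\bR$, to restrict to those $\bt$ with $\rho(t^i,u^i)\le r_j$ for all $i$, and to bound the resulting probability by $Cr_j^{kd}p^{-\beta}$.

Write $V=V_\bu$ and $X'(s)=X(s)-\E[X(s)\mid V]$. The field $X'$ is independent of $V$ and vanishes at each $u^i$. Set
\[
\omega_l'=r_l^{-1}\sum_{i=1}^k\ \sup_{\rho(s,u^i)\le2r_l}|X'(s)|,\qquad S=\sum_{l\in J}\omega_l'.
\]

\emph{Step 1: the tail of $S$.} The field $X'$ also satisfies \eqref{incr}. By \eqref{doubling}, a $\rho$-ball of radius $2r$ is covered by at most $C(r/\eta)^C$ balls of radius $\eta\le r$. Dudley's bound and Borell's inequality show that each moment of $\omega_l'$ is bounded, uniformly in $l$ and $\bu$. In particular, $\E S\le Cp$.

The variable $S$ is the supremum of the centered Gaussian variables
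\begin{equation}\label{process}
\sum_{i=1}^k\sum_{l\in J}r_l^{-1}e_{i,l}\cdot X'(s_{i,l}),\qquad|e_{i,l}|=1,\quad\rho(s_{i,l},u^i)\le2r_l.
\end{equation}
Replacing each $X'(s_{i,l})$ by $X(s_{i,l})-X(u^i)$ adds an independent term, so it can only increase the variance. For $l\ge l'$, we claim that
\[
\bigl|\E\bigl[(X^1(s_{i,l})-X^1(u^i))(X^1(s_{i,l'})-X^1(u^i))\bigr]\bigr|\le\frac{Cr_lr_{l'}}{\log(2+l-l')}.
\]
If $\rho(s_{i,l'},u^i)\le2\sqrt{r_lr_{l'}}$, this follows from \eqref{incr} and the Cauchy--Schwarz inequality. Otherwise $\rho(s_{i,l'},u^i)\ge2^{(l-l')/2}\rho(s_{i,l},u^i)$, and it follows from (A1). Hence the variance of \eqref{process} is at most
\[
C\sum_{l,l'\in J}\frac1{\log(2+|l-l'|)}\le\frac{C|J|^2}{\log(1+|J|)}\le\frac{Cp^2}{\log(1+p)}.
\]
By Borell's inequality, there is a constant $\lambda'$, depending on $\beta$, such that
\begin{equation}\label{tail}
\P\{S>\lambda'p\}\le p^{-2\beta}.
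\end{equation}

\emph{Step 2: the position of $V$.} Suppose that $\rho(t^i,u^i)\le r_j$ and $|X(t^i)-z|\le2br_j$ for all $i$. Let $\mathbf z=(z,\dots,z)$. By \eqref{regress},
\[
|V-\mathbf z|\le r_j\bigl(2kb+kC_1|V|+\omega_j'\bigr).
\]
Since $|V|\le|\mathbf z|+|V-\mathbf z|$ and $kC_1r_j\le\frac12$, this implies
\begin{equation}\label{position}
|V-\mathbf z|\le Cr_j(1+\omega_j').
\end{equation}
In particular, $|V|\le C(1+r_jS)$. For $l\le j$, \eqref{regress} also gives $\Omega_l(\bt)\le2\omega_l'+kC_1|V|$. Since $|J|r_j\le(j+1)2^{-j}\le1$, we obtain
\[
\sum_{l\in J}\Omega_l(\bt)\le2S+C|J|(1+r_jS)\le C_3(p+S).
\]

Choose $\lambda=C_3(1+\lambda')$. The event under consideration then implies both \eqref{position} and $S>\lambda'p$. The vector $V$ has a bounded density and is independent of $X'$. So the probability of this event is at most
\[
Cr_j^{kd}\,\E\bigl[(1+\omega_j')^{kd}\one\{S>\lambda'p\}\bigr]\le Cr_j^{kd}p^{-\beta},
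\]
by the Cauchy--Schwarz inequality and \eqref{tail}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{fast}]
Take $\lambda$ from Lemma \ref{LD} with $\beta=4k+4$, and set $\Lambda=5\lambda$. For integers $q\ge1$ and $x\in A_n$, let
\[
J_q(x)=\{j\le n:a_j(x)>2^{-q}\}.
\]
Then $|J_q(x)|\le2^q$, and
\[
a_j(x)\le\sum_{q\ge1}2^{-q}\one\{j\in J_q(x)\}\le2a_j(x).
\]
Let $\cB_q$ be the event that, for some $\bt\in\bR^0$ and $x\in A_n$, the event $E(\bt,x)$ occurs and
\begin{equation}\label{level}
\sum_{l\in J_q(x)}\Omega_l(\bt)>\lambda\bigl(|J_q(x)|\vee2^{q/2}\bigr).
\end{equation}
If \eqref{level} fails for every $q$, then
\[
\sum_ja_j(x)\Omega_j(\bt)\le\lambda\sum_{q\ge1}2^{-q}\bigl(|J_q(x)|+2^{q/2}\bigr)\le5\lambda.
\]
Therefore $\cB\subset\bigcup_q\cB_q$.

Fix $q$. To each $x\in A_n$ with $J_q(x)\ne\varnothing$, attach the triple $(j,\Delta,J)$, where
\[
J=J_q(x),\qquad j=\max J,\qquad\Delta=\Delta_j(x).
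\]
We need two facts about the triples that arise.

First, H\"older's inequality and \eqref{potential} give $2^{-q}<a_j(x)\le w_j\mu(\Delta)^{1/k}$. Hence
\begin{equation}\label{heavy}
w_j^{-k}\le2^{2kq}w_j^k\mu(\Delta)^2.
\end{equation}

Second, at most $2^q$ sets $J$ occur with a given pair $(j,\Delta)$. Indeed, for $x\in\Delta\cap A_n$ and $l\le j$,
\[
\frac{a_l(x)}{w_l}=\int_{\Delta_l(x)\setminus\Delta}G(x,y)^{k-1}\,\mu(dy)+\frac{a_j(x)}{w_j}.
\]
The integral is the same for all $x\in\Delta$, because this is true of $\Delta_l(x)$ and, for $y\notin\Delta$, of $G(x,y)$. So the set $J_q(x)\cap\{0,\dots,j\}$ is a nondecreasing function of the single number $a_j(x)$. The sets $J$ in question are thus totally ordered by inclusion. Each is determined by its cardinality, which lies between $1$ and $2^q$.

For each triple, fix $z\in\Delta\cap A_n$. If $x$ has this triple and $E(\bt,x)$ occurs, then $|X(t^i)-z|\le2br_j$ for all $i$. Apply Lemma \ref{LD} with $p=|J|\vee2^{q/2}$, sum over the triples, and use \eqref{heavy}:
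\[
\P(\cB_q)\le C\,2^q\,2^{-\beta q/2}\,2^{2kq}\sum_{j=0}^n\sum_{\Delta\in\cD_j}w_j^k\mu(\Delta)^2.
\]
Since $\sum_jw_j^k\one\{y\in\Delta_j(x)\}\le G(x,y)^k$, the double sum is at most $m$. By the choice of $\beta$, we get $\P(\cB_q)\le C2^{-q}m$. Summing over $q$ completes the proof.
\end{proof}

For Proposition \ref{detect}, we need the law of the increments under $\Pi_\bt$. For $t\in R_i$ and $j\ge0$, let
\[
F_j(t)=\{s:\rho(s,t)\le r_j,\ s_N-t_N>h_N(r_{j+1})\}\subset R_i'.
\]
These sets are disjoint for different $j$. By \eqref{doubling}, $F_j(t)$ has volume at least $v(r_j)/2$.

\begin{lemma}\label{kernel}
Let $\bt\in\bR$, let $j_1,\dots,j_k\ge0$, and let $s^i\in F_{j_i}(t^i)$. Set
\[
Y=\bigl(r_{j_i}^{-1}(X(s^i)-X(t^i))\bigr)_{i\le k}\in\R^{kd}.
\]
There is a centered Gaussian density $\varphi$ on $\R^{kd}$, with covariance $\Sigma$ satisfying $c\,\mathrm{Id}\le\Sigma\le C\,\mathrm{Id}$, such that for all Borel $f\ge0$,
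\[
\Pi_\bt f(V_\bt,Y)=\int f(V_\bt,z)\,\varphi(z-\Pi_\bt Y)\,dz\qquad\text{a.s.}
\]
\end{lemma}

\begin{proof}
Write $\cF^i$ for $\cF^i_{t^i_N}$. Define $Y^{(k+1)}=Y$ and $Y^{(i)}=\E[Y^{(i+1)}\mid\cF^i]$, so that $Y^{(1)}=\Pi_\bt Y$. The vector $V_\bt$ is measurable with respect to every $\cF^i$. The difference $Y^{(i+1)}-Y^{(i)}$ is centered Gaussian and independent of $\cF^i$. So each conditional expectation convolves $f$, in its second variable, with a centered Gaussian law. Together they convolve it with the centered Gaussian law of covariance
\[
\Sigma=\sum_{i=1}^k\Cov\bigl(Y^{(i+1)}-Y^{(i)}\bigr)=\Cov(Y)-\Cov(Y^{(1)}).
\]
By \eqref{incr}, $\Sigma\le C\,\mathrm{Id}$. Let $\zeta=(\zeta_1,\dots,\zeta_k)\in(\R^d)^k$. As $Y^{(i)}$ is $\cF^i$-measurable,
\[
k\,\zeta^T\Sigma\zeta\ge\bigl\|\zeta\cdot(Y-Y^{(i)})\bigr\|_2^2\ge\Var(\zeta\cdot Y\mid\cF^i)
=r_{j_i}^{-2}|\zeta_i|^2\Var(X^1(s^i)\mid\cF^i).
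\]
The equality holds because $X(s^i)$ is the only value appearing in $Y$ that is not $\cF^i$-measurable. By (A2) with $\ell=N$ and $h=h_N(r_{j_i+1})$, the right-hand side is at least $c|\zeta_i|^2$. This holds for each $i$, so $\Sigma\ge c\,\mathrm{Id}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{detect}]
Fix $\bt$ and $x$, and write $\Pi=\Pi_\bt$ and $E=E(\bt,x)$. For $\bj=(j_1,\dots,j_k)\in\{0,\dots,n\}^k$, set
\[
\Delta_\bj=\bigcap_i\Delta_{j_i}(x),\qquad\pi(\bj)=w_{j_1}\cdots w_{j_k}\,\mu(\Delta_\bj),\qquad
\chi_\bj=\one\Bigl\{\sum_i\omega_{j_i}(t^i)\le2\Lambda\Bigr\}.
\]
By \eqref{potential}, $\pi$ is a probability measure, and each of its $k$ marginals is $(a_j(x))_{j\le n}$. So on $E\setminus\cB$,
\[
\sum_\bj\pi(\bj)\sum_i\omega_{j_i}(t^i)=\sum_ja_j(x)\Omega_j(\bt)\le\Lambda,
\]
and Markov's inequality gives $\sum_\bj\pi(\bj)\chi_\bj\ge\frac12$ there. The event $E$ is determined by $V_\bt$, so multiplication by $\one_E$ commutes with $\Pi$. Therefore
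\begin{equation}\label{half}
\sum_\bj\pi(\bj)\,\Pi\chi_\bj\ge\tfrac12(1-\Pi\one_\cB)\qquad\text{a.s.\ on }E.
\end{equation}

Now fix $\bj$, points $s^i\in F_{j_i}(t^i)$ and $y\in\Delta_\bj$. Let $Y$ and $\varphi$ be as in Lemma \ref{kernel}. Since $|Y|\le\sum_i\omega_{j_i}(t^i)$,
\[
\Pi\chi_\bj\le\Pi\one\{|Y|\le2\Lambda\}=\int_{|z|\le2\Lambda}\varphi(z-\Pi Y)\,dz.
\]
As $\Sigma\le C\,\mathrm{Id}$, Chebyshev's inequality shows that $|\Pi Y|\le C$ on the event $\{\Pi\chi_\bj>\frac18\}$.

On $E$, the set
\[
\bigl\{z\in(\R^d)^k:\ |X(t^i)+r_{j_i}z_i-y|\le\eps\text{ for all }i\bigr\}
\]
has volume $c\prod_i(\eps/r_{j_i})^d$. It is contained in $\{\max_i|z_i|\le2b\}$, because $\eps\le r_{j_i}$ and $|x-y|\le\sqrt d\,r_{j_i}$. When $|\Pi Y|\le C$, the two bounds on $\Sigma$ give $\varphi(z-\Pi Y)\ge c$ on this set. Lemma \ref{kernel} now shows that, a.s.\ on $E$,
\[
\Pi\Bigl(\prod_i\eps^{-d}\one\{|X(s^i)-y|\le\eps\}\Bigr)\ge c\,\bigl(\Pi\chi_\bj-\tfrac18\bigr)^+\prod_ir_{j_i}^{-d}.
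\]

The right-hand side does not depend on $\bs$ or $y$. Integrate over $\bs\in\prod_iF_{j_i}(t^i)$ and, with respect to $\mu$, over $y\in\Delta_\bj$. These product sets are disjoint subsets of $\bR'$ for different $\bj$, so we may sum over $\bj$. Using \eqref{half}, we find that a.s.\ on $E$,
\[
\Pi L_\eps(\mu)\ge c\sum_\bj\pi(\bj)\bigl(\Pi\chi_\bj-\tfrac18\bigr)\ge c\bigl(\tfrac38-\tfrac12\Pi\one_\cB\bigr).
\]
The proposition follows with $C_2=1/c$.
\end{proof}

\end{document}
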